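\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\CIc}{C^\infty_{\rm c}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\bS}{\boldsymbol\Sigma}
\newcommand{\hM}{\widehat M}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\WF}{\operatorname{WF}_h}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Open quantum maps for arbitrary trapped sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and statement of the results}

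This paper reduces the semiclassical analysis of scattering resonances to that of an open quantum map, assuming only that the classical flow has no fixed point. It then examines how small the resulting matrix can be made. Nonnenmacher, Sj\"ostrand and Zworski \cite{NSZ1} obtained such a reduction when the trapped set has a Poincar\'e section whose boundary it avoids. For hyperbolic flows that condition means that the trapped set is topologically one dimensional.

The basic example is the Schr\"odinger operator
\begin{equation}\label{schr}
P=-h^2\Delta+V(x)-1,\qquad V\in\CIc(\RR^n;\RR),\quad n\ge2 ,
\end{equation}
and the general class of operators is described in \S\ref{s:ass}. Let $p$ be the principal symbol of $P$, let $\Phi^t=\exp(tH_p)$, and let $K_E$ be the union of the bounded trajectories in $p^{-1}(E)$. We assume
\begin{equation}\label{nofix}
dp\neq0\quad\text{on }p^{-1}(0),
\end{equation}
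which is necessary for the existence of a section transversal to all of $K_0$. Resonances are the poles of the continuation of the cutoff resolvent from $\Im z>0$, and are always counted with multiplicity. We look for them in
\[
\cR(\delta,M_0,h)=[-\delta,\delta]+i[-M_0h\log(1/h),M_0h\log(1/h)].
\]

If $K_0$ meets the boundary of a section, the first return map is in general discontinuous there. We therefore use semi-transparent sections. A \emph{weighted section} is a finite disjoint union $\bS=\bigsqcup_{j\in\mathcal J}\Sigma_j$ of small discs in $p^{-1}(0)$, transversal to the flow, together with a function $a\in\CIc(\bS;[0,1])$, such that every trajectory in $K_0$ meets the interior of $\{a=1\}$. Weighted sections always exist (Lemma \ref{l:sec}). A trajectory segment from $\sigma\in\bS$ to $\sigma'\in\bS$ defines a local symplectomorphism, its \emph{holonomy}. We give the segment the weight
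\begin{equation}\label{weight}
a(\sigma')\,\prod_{\sigma''}\big(1-a(\sigma'')^2\big)\,a(\sigma),
\end{equation}
where $\sigma''$ runs over its intermediate crossings of $\bS$. One may think of the trajectory as being stopped with probability $a^2$ at each crossing. The weight is smooth, and it vanishes for long segments. If $\partial\bS\cap K_0=\emptyset$ we can take $a=1$ near $K_0\cap\bS$. Near $K_0$ only the Poincar\'e map then survives, with weight one.

\begin{thm}\label{t:1}
Suppose that $P$ is as in \S\ref{s:ass}, that \eqref{nofix} holds, and that $(\bS,a)$ is a weighted section. There exist $\delta>0$, an entire family of operators $\cM(z,h)$ on $L^2(\RR^{n-1})^{\mathcal J}$, and orthogonal projections $\Pi_h$ of rank $\cO(h^{1-n})$, with the following properties.

For $z\in[-\delta,\delta]$, $\cM(z,h)$ is a finite sum of $h$-Fourier integral operators of order zero, quantizing the holonomies at energy $z$ with the weights \eqref{weight}.

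For every $M_0>0$ and $h<h_0(M_0)$ there is a holomorphic family of matrices $M(z,h)$, $z\in\cR(\delta,M_0,h)$, acting on the range of $\Pi_h$, such that
\begin{equation}\label{main}
M(z,h)=\Pi_h\cM(z,h)\Pi_h+\cO(h^\infty),\qquad \|M(z,h)\|\le Ce^{C|\Im z|/h},
\end{equation}
and the resonances of $P$ in $\cR(\delta,M_0,h)$ are the zeros of
\[
\zeta(z,h)=\det(I-M(z,h)),
\]
with the same multiplicities. Increasing $M_0$ only continues $M(z,h)$ analytically.
\end{thm}

This removes the hypothesis on the section from \cite[Theorem 1]{NSZ1}. The flow need not be hyperbolic, and $K_0$ may have any dimension, or positive measure. The remainder $\cO(h^L)$ of that theorem becomes $\cO(h^\infty)$, and $\cM(z,h)$ contains no exponential weights.

In discs $D(0,\beta h)$ with $\beta$ fixed, the matrix can be made much smaller. Let $\vol$ be the Liouville measure on $p^{-1}(0)$. Fix a large $R_1$, and let $\mathcal T(t)$ be the set of points of $p^{-1}(0)$ which stay in $\{|x|\le R_1\}$ during the time interval $[0,t]$. Put
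\[
\mathcal V(t)=\vol\mathcal T(t),\qquad
\Lambda_{\max}=\limsup_{t\to\infty}t^{-1}\log\sup_{\mathcal T(t)}\|d\Phi^t\| .
\]

\begin{thm}\label{t:2}
Under the assumptions of Theorem \ref{t:1}, let $K_0\ne\emptyset$ and fix $\beta>0$. For small $h$, the resonances in $D(0,\beta h)$ are the zeros, with multiplicities, of $\det(I-M_Z(z,h))$. Here $M_Z$ is a holomorphic, uniformly bounded family of matrices, whose size can be taken to be at most
\begin{enumerate}
\item[(a)] $Ch^{1-n}\,\mathcal V\big(\Lambda^{-1}\log(1/h)\big)$, for any fixed $\Lambda>\Lambda_{\max}$;
\item[(b)] $Ch^{1-n}\vol\{\rho\in p^{-1}(0):d(\rho,K_0)\le h^{1/2}\}$, if the flow is hyperbolic on $K_0$.
\end{enumerate}
The same expressions bound the number of resonances in $D(0,\beta h)$.
\end{thm}

The matrix $M_Z$ is a Schur complement of the matrix of $M$ in a frame of wave packets. In case (a) it is simply a submatrix, up to $\cO(h^\infty)$. If $K_0$ has pure Minkowski dimension $2\nu_0+1$, the size in (b) is $\cO(h^{-\nu_0})$.

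One would like to have this fractal size on all of $\cR(\delta,M_0,h)$. Our last result shows that this is false, and that it fails as soon as $\beta$ is unbounded. Let $\BB\subset\RR^n$ be an open ball centered at $0$, and let $\mathcal X$ be the Fr\'echet space of smooth real potentials supported in $\overline\BB$. Call $V\in\mathcal X$ \emph{admissible} if \eqref{nofix} holds for \eqref{schr} and $K_0$ is not open in $p^{-1}(0)$. This excludes only the case where $K_0$ is empty or consists of compact components of $p^{-1}(0)$. Potentials satisfying \eqref{nofix} which have a hyperbolic closed orbit in the unbounded component form an open set of admissible potentials. Let $N_V(\beta,h)$ be the number of resonances of \eqref{schr} in the open disc $D(0,\beta h)$.

\begin{thm}\label{t:3}
Let $\beta(h)\to\infty$ as $h\to0$, with $\beta(h)\le\log(1/h)$.
\begin{enumerate}
\item[(i)] For every admissible $V$ there are real $W_h\in\CIc(\BB)$, with $W_h=\cO(h^\infty)$ in $C^\infty$, such that $N_{V+W_h}(\beta(h),h)\ge h^{1-n+o(1)}$ as $h\to0$.
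\item[(ii)] If $\mathcal U\subset\mathcal X$ is an open set of admissible potentials, then for $V$ in a residual subset of $\mathcal U$,
\[
\limsup_{h\to0}\frac{\log N_V(\beta(h),h)}{\log(1/h)}=n-1 .
\]
\end{enumerate}
\end{thm}

In view of Lemma \ref{l:jensen}, the exponent $1-n$ in Theorem \ref{t:1} is thus optimal among polynomially bounded matrices whose norm is at most $1/2$ at some point of $D(0,\beta(h)h)$. This is so even when $K_0$ is a single hyperbolic orbit, in which case $N_V(\beta,h)=\cO(1)$ for each fixed $\beta$.

\medskip
\noindent{\em Relation to Weyl bounds.}
The counting statement in Theorem \ref{t:2}(b) is the fractal Weyl bound of Sj\"ostrand and Zworski \cite{SZ07}, which goes back to \cite{Sj90}. A quantum map of that size was constructed in \cite{NSZ2} for topologically one dimensional trapped sets. What is new in (b) is the quantum map in the general case.

The counting statement in (a) improves the bound of Dyatlov and Galkowski \cite{DG} for general trapping, stated there for Laplacians on manifolds with Euclidean ends. With $t_e=\log(1/h)/(2\Lambda_{\max})$ their bound is
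\[
Ch^{1-n}\min\big[\mathcal V((1-\varepsilon)t_e),\ e^{2\beta t_e}\mathcal V(2(1-\varepsilon)t_e)\big],
\]
and (a) gives $Ch^{1-n}\mathcal V(2(1-\varepsilon)t_e)$. If $\mathcal V$ decays at an exponential rate $\gamma>0$, the exponent of $1/h$ drops from $n-1-\max(\gamma-\beta,\gamma/2)/\Lambda_{\max}$ to $n-1-\gamma/\Lambda_{\max}$.

We do not recover the finer bounds known in thin strips for hyperbolic quotients \cite{Dy,Cu1,So}. Nor do we prove the conjectured fractal lower bound for fixed $\beta$. For examples with fixed points where such a lower bound fails, see \cite{BFRZ}.

\medskip
\noindent{\em Comments on the methods.}
The normal form and the local monodromy operators are those of \cite{SZ02,NSZ1}, and finite rank absorbing perturbations were used in \cite{SZ07}. The new ingredient in Theorem \ref{t:1} is an absorbing term of rank $\cO(h^{1-n})$ which reads a wave just before a disc and cancels a prescribed part of it just after. Resolvent bounds are obtained from propagation of singularities by contradiction, as in \cite{BFRZ2}.

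Theorem \ref{t:3} uses three earlier ideas. Complex symmetry was used to lift small singular values by multiplicative perturbations in \cite{Sj14}. Plurisubharmonic functions give generic lower bounds in \cite{Ch,CH}; see \cite{Cu2} for a recent result. Quasimodes along half-trapped trajectories appear in \cite{DW}. The counting results just cited concern much larger regions of the plane. For Ruelle resonances, the abundance of resonances in the smooth category was observed in \cite{Je}.

\medskip
\noindent{\em Organization of the paper.}
In \S\ref{s:2} we state the assumptions and construct weighted sections, and in \S\ref{s:3} we collect the analytic tools. The Grushin problem is solved microlocally in \S\ref{s:4}. It is shown to be well posed in \S\ref{s:5}, which gives Theorem \ref{t:1}. Theorems \ref{t:2} and \ref{t:3} are proved in \S\ref{s:6} and \S\ref{s:7}.

\section{Assumptions and classical dynamics}\label{s:2}

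\subsection{The operator}\label{s:ass}
We consider the operators on $\RR^n$, $n\ge2$, of \cite[\S2.1]{NSZ1}. Thus $P=\sum_{|\alpha|\le2}c_\alpha(x,h)(hD_x)^\alpha$ is self-adjoint and classically elliptic. Its coefficients are bounded with all their derivatives, they satisfy $c_\alpha=c^0_\alpha(x)+\cO(h)$, and they are independent of $h$ for $|\alpha|=2$. They extend holomorphically, with the same bounds, to $\{|\Re x|>C,\ |\Im x|<|\Re x|/C\}$. In that set the full symbol tends to $\xi^2-1$ as $x\to\infty$, uniformly in $h$.

By the Cauchy estimates there is $R_0$ such that
\begin{equation}\label{convex}
H_p^2|x|^2\ge1\quad\text{when }|x|\ge R_0,\ |p|\le1/2 .
\end{equation}
At these energies, a trajectory which leaves a ball $\{|x|\le R\}$, $R\ge R_0$, in either time direction, goes to infinity with $|x|$ monotone. In particular, a segment with endpoints in such a ball stays in it.

\subsection{Weighted sections}
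By \eqref{nofix}, each point of $p^{-1}(0)$ has a symplectic chart $\kappa(\rho,t,E)$, with $\rho\in T^*\RR^{n-1}$ and $(t,E)\in T^*\RR$, in which $p\circ\kappa=E$. The flow is then translation in $t$. If the chart is small, there is an $h$-Fourier integral operator $U$ associated with $\kappa$ such that, microlocally in the chart, $U$ is unitary and $U^*PU=hD_t$; see \cite[Proposition 3.5]{SZ02}. We take $U$ with compact wavefront set and compactly supported kernel.

A \emph{disc} is a set $\kappa(B\times\{(0,0)\})$, where $B$ is an open ball such that $\overline B\times\{(0,0)\}$ lies in such a chart. We identify the disc with $B$. The discs $\Sigma_j\simeq B_j$ of a weighted section are required to have disjoint closures. We write $a_j=a|_{\Sigma_j}$, and $\bS^{\rm op}$ for the interior of $\{a=1\}$.

\begin{lem}\label{l:sec}
Every neighbourhood of $K_0$ contains a weighted section.
\end{lem}
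\begin{proof}
Cover $K_0$ by finitely many small flow boxes $\kappa(B\times I\times\{0\})$, with $I$ an interval, and treat them one at a time. For $\rho\in\overline B$, the segment $\kappa(\{\rho\}\times I\times\{0\})$ meets the closures of the discs already chosen in finitely many points, by transversality. So there are a ball $B_\rho$ centered at $\rho$, and an open interval of times $t\in I$, for which $\kappa(\overline B_\rho\times\{(t,0)\})$ misses those closures. Finitely many of the concentric balls of half the radius cover $\overline B$. Assign distinct times $t$ to them, add the corresponding discs, and take $a=1$ on the smaller balls.
\end{proof}

Fix a weighted section. Choose $\epsilon,\delta_0>0$ so that the boxes
\[
\Omega_j=\kappa_j\big(\overline B_j\times[-3\epsilon,3\epsilon]\times[-\delta_0,\delta_0]\big)
\]
are disjoint and lie in their charts. Two crossings of $\bS$ are then separated by a time at least $6\epsilon$. Increasing $R_0$ if necessary, we assume that the boxes, and the supports of all functions in the ranges of the $U_j$, lie over a compact subset of $\{|x|<R_0\}$. We take $R_1>R_0$.

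\subsection{Holonomies and itineraries}
Suppose that $\Phi^\tau\sigma=\sigma'$, with $\sigma\in\Sigma_k$, $\sigma'\in\Sigma_j$ and $\tau>0$. The holonomy at energy $E$ is the symplectomorphism $F_E$ defined near $\sigma$ by
\[
\Phi^{\tau(\rho,E)}\kappa_k(\rho,0,E)=\kappa_j(F_E(\rho),0,E),\qquad\tau(\sigma,0)=\tau .
\]

\begin{lem}\label{l:past}
A trajectory in $p^{-1}(0)$ which is bounded in the past crosses $\bS^{\rm op}$ at arbitrarily negative times. Moreover, if $|E|$ is small, the past trajectory of every point of $p^{-1}(E)\cap\{|x|\le R_0+1\}$ either reaches $|x|=R_0+2$ or meets $\kappa_j(\rho,0,E)$ for some $j$ and some $\rho\in\bS^{\rm op}\cap\Sigma_j$.
\end{lem}
\begin{proof}
The limit set of the trajectory in the past is a nonempty invariant subset of $K_0$. So it contains a point of $\bS^{\rm op}$, and transversality gives the first claim. The second claim follows for $E=0$. Both alternatives are open conditions, so by compactness it holds for small $E$.
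\end{proof}

For $\sigma_0\in\supp a$, let $\sigma_1,\sigma_2,\dots$ be the successive points at which the strict past of $\sigma_0$ meets $\supp a$. We stop at the first one which lies in $\bS^{\rm op}$. By Lemma \ref{l:past} we obtain a finite list $\sigma_0,\dots,\sigma_m$, $\sigma_l\in\Sigma_{j_l}$, called the \emph{itinerary} of $\sigma_0$. Either $m\ge1$ and $\sigma_m\in\bS^{\rm op}$, or the past of $\sigma_m$ escapes to infinity without meeting $\supp a$ again.

\section{Preliminaries}\label{s:3}

We use the semiclassical calculus of \cite{Zw}. For polynomially bounded families, ``$u\equiv u'$ near $\sigma$'' means that $\sigma\notin\WF(u-u')$.

\subsection{Complex scaling}
Let $P_\theta$ be obtained from $P$ by complex scaling outside $B(0,R)$, with $R>R_0+3$ large and $\theta=M_1h\log(1/h)$; see \cite[\S3.4]{NSZ1}. Fix $q\in\CIc(B(0,R_0+1);[0,1])$ equal to $1$ on $B(0,R_0)$. We use the following known facts.

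\begin{prop}\label{p:nt}
There is $\delta_1>0$ such that, for any $M_0\ge1$, if $M_1$ is large and $h$ is small, the following holds for $z\in\cR(\delta_1,2M_0,h)$. The operator $P_\theta-z:H^2_h\to L^2$ is Fredholm of index zero, and the eigenvalues of $P_\theta$ in this region are the resonances, with multiplicities. For $\Im z>0$ and $\chi\in\CIc(B(0,R))$,
\begin{equation}\label{cut}
\chi(P_\theta-iq-z)^{-1}\chi=\chi(P-iq-z)^{-1}\chi ,
\end{equation}
and the same is true without $q$. Finally,
\begin{equation}\label{nt}
\|(P_\theta-iq-z)^{-1}\|_{L^2\to H^2_h}\le h^{-C}.
\end{equation}
\end{prop}

The bound \eqref{nt} is the nontrapping estimate of \cite{Ma} and \cite[\S4]{SZ07}, with an absorbing potential. We recall why it holds. By \cite[\S3.6]{NSZ1} and \cite[\S6.1]{NZ}, there is a real compactly supported weight $G=\cO(h\log(1/h))$ with the following property. Near the energy surfaces $|p|\le\delta_1$, and outside a small neighbourhood of the trapped sets, the symbol of $e^{-G^w/h}P_\theta e^{G^w/h}$ has imaginary part at most $-\theta/C$, with $C$ independent of $M_1$. On that neighbourhood $q=1$. The sharp G\aa rding inequality and ellipticity then bound the inverse of the conjugated operator by $\cO(1/h)$, and $\|e^{\pm G^w/h}\|\le h^{-C}$.

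From now on $\delta<\min(\delta_0,\delta_1)$, $M_0\ge1$, and $z\in\cR(\delta,M_0,h)$.

\subsection{Propagation}
We have
\begin{equation}\label{duh}
u=e^{-iT(P-z)/h}u+\frac ih\int_0^Te^{-it(P-z)/h}(P-z)u\,dt ,
\end{equation}
and for bounded $t$ the factor $e^{itz/h}$ is polynomially bounded. Let $\chi\in\CIc(B(0,R))$ equal $1$ on $B(0,R_0+3)$, and apply \eqref{duh} to $\chi u$. Egorov's theorem gives the following statement.
\begin{quote}
(P)\ If $\Phi^{[0,T]}(\sigma)$ lies in $\{|x|<R_0+3\}$ and misses $\WF((P_\theta-z)u)$, then $u\equiv e^{-iT(P-z)/h}\chi u$ near $\Phi^T\sigma$.
\end{quote}

\begin{lem}\label{l:out}
Let $\chi_1\in\CIc(B(0,R_0+1))$ and $b\in\CIc(T^*B(0,R_0+3))$. Suppose that the past trajectories of $\supp b$ stay in $\{|x|>R_0+1\}$. Then $b^w(P_\theta-iq-z)^{-1}\chi_1=\cO(h^\infty)$.
\end{lem}
\begin{proof}
First let $\Im z\ge h\log(1/h)$. By \eqref{cut} we may consider $u=(P-iq-z)^{-1}\chi_1f$, with $\|f\|=1$. Then $\|u\|=\cO(1/h)$, and $(P-z)u$ is supported in $\supp\chi_1\cup\supp q$. So \eqref{duh} gives $\|b^wu\|=\cO(h^{T-1})$ for every $T$.

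For general $z$ we use the maximum principle, as in \cite{TZ}. By \eqref{nt}, the operator is holomorphic and polynomially bounded in the rectangle
\[
\Re z+h\log(1/h)\big([-1,1]+i[-2M_0,2M_0]\big).
\]
It is $\cO(h^\infty)$ on the top side, whose harmonic measure seen from $z$ is bounded below independently of $h$. The two-constants theorem finishes the proof.
\end{proof}

\subsection{Monodromy operators}\label{s:mono}
Choose $\phi_+\in\CIc((-\epsilon,0))$ and $\phi_-\in\CIc((0,\epsilon))$, each with integral $1$. Choose $\phi_0\in\CIc((-3\epsilon,3\epsilon))$ equal to $1$ near $[-2\epsilon,2\epsilon]$. For $u\in L^2(\RR^n)$ and $v\in L^2(\RR^{n-1})$ put
\begin{gather*}
S_j(z)u=\int\phi_+(t)e^{-itz/h}(U_j^*u)(\cdot,t)\,dt,\\
J_j(z)v=U_j\big(\phi_-(t)e^{itz/h}v\big),\qquad
\cK_j(z)v=U_j\big(\phi_0(t)e^{itz/h}v\big).
\end{gather*}
Thus $\cK_jv$ is the local solution of $(P-z)u=0$ with transversal data $v$. The operator $S_j$ reads the data just before $\Sigma_j$, and $J_jv$ is a source placed just after $\Sigma_j$.

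Consider a segment of length $\tau$ from $\sigma\in\Sigma_k$ to $\sigma'\in\Sigma_j$, and a cutoff $b$ with small support, equal to $1$ near $\sigma$. Put
\begin{equation}\label{T}
T(z)=S_j(z)\,e^{-i(\tau-2\epsilon)(P-z)/h}\,\cK_k(z)\,b^w .
\end{equation}
This is the monodromy operator of \cite[\S4]{SZ02} and \cite[\S4.2]{NSZ1}. For small real $z$ it is an $h$-Fourier integral operator of order zero associated with $F_z$, and it is microlocally unitary near $\sigma$. The operators of consecutive segments compose, microlocally, to the operator of their union. Clearly $T(z)$ is entire and $\|T(z)\|\le Ce^{C|\Im z|/h}$.

For complex $z$ the cutoffs $\phi_\bullet$ are multiplied by $e^{\pm t\Im z/h}$. These factors are polynomially bounded, and their derivatives cost only powers of $\log(1/h)$. Hence all the operators above move wavefront sets as they do for $\Re z$. If $|z|\le\beta h$ with $\beta$ fixed, the whole factors $e^{\pm itz/h}$ are bounded in $C^\infty$. In that case $T(z)$ is, uniformly in $z$, a Fourier integral operator of order zero associated with $F_0$.

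\subsection{Counting zeros}
\begin{lem}\label{l:jensen}
Let $M(z)$ be a holomorphic $r\times r$ matrix on $D(0,4\beta h)$ with $\|M(z)\|\le B$. Suppose that $\|M(z_0)\|\le1/2$ for some $|z_0|\le\beta h$. Then $\det(I-M)$ has at most $Cr\log(2+B)$ zeros in $D(0,\beta h)$, where $C$ is an absolute constant.
\end{lem}
\begin{proof}
The modulus of the determinant is at most $(1+B)^r$ everywhere, and at least $2^{-r}$ at $z_0$. Apply Jensen's formula in $D(z_0,3\beta h)$.
\end{proof}

\section{A Grushin problem and its microlocal solution}\label{s:4}

\subsection{The problem}
Let $\tilde a_j\in\CIc(B_j;[0,1])$ equal $1$ near $\supp a_j$, and let $\Pi_j$ be the spectral projection of $\tilde a_j^w$ on $[1/2,\infty)$. Its rank is at most $4\|\tilde a_j^w\|_{\rm HS}^2=\cO(h^{1-n})$. Since $I-\Pi_j=g(\tilde a_j^w)(I-\tilde a_j^w)$ for a function $g$ with $|g|\le2$, we have
\[
A_j:=\Pi_ja_j^w\Pi_j=a_j^w+\cO(h^\infty).
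\]
Put $\Pi_h=\operatorname{diag}(\Pi_j)$ and
\[
R_+(z)u=\big(A_jS_j(z)u\big)_{j\in\mathcal J},\qquad
R_-(z)v=\sum_jJ_j(z)A_jv_j .
\]
These operators are polynomially bounded. The position of the supports of $\phi_\pm$ shows that they are uniformly bounded for $\Im z\ge0$. We consider the Grushin problem
\begin{equation}\label{grushin}
\begin{pmatrix}\frac ih(P_\theta-z)&R_-(z)\\R_+(z)&-I\end{pmatrix}:
H^2_h\oplus\operatorname{Ran}\Pi_h\longrightarrow L^2\oplus\operatorname{Ran}\Pi_h .
\end{equation}
It is well posed exactly when
\[
\cQ(z)=\tfrac ih(P_\theta-z)+R_-(z)R_+(z)
\]
is invertible.

\subsection{The quantum map}
Let $\sigma_0\in\supp a$ have itinerary $\sigma_0,\dots,\sigma_m$. Let $T_l(z)$ be the operator \eqref{T} of the segment from $\sigma_l$ to $\sigma_{l-1}$, and put
\begin{equation}\label{Msigma}
\cM_{\sigma_0}(z)v=\sum_{l=1}^mT_1\big(I-(a^w_{j_1})^2\big)T_2\cdots\big(I-(a^w_{j_{l-1}})^2\big)T_l\,a^w_{j_l}v_{j_l}.
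\end{equation}
The next proposition concerns sequences with $h\to0$ and $\Re z\to E$.

\begin{prop}\label{p:micro}
Each $\sigma_0\in\supp a$ has a neighbourhood $\omega\subset\Sigma_{j_0}$ and a number $\delta>0$, both independent of $M_0$, with the following property. If $u$ and $v$ are polynomially bounded, $z\in\cR(\delta,M_0,h)$, and
\begin{equation}\label{eq}
\cQ(z)u=R_-(z)v+\cO(h^\infty),
\end{equation}
then $S_{j_0}(z)u\equiv\cM_{\sigma_0}(z)v$ in $\omega$.
\end{prop}
\begin{proof}
Define the incoming and outgoing data
\[
w_j=S_ju,\qquad w_j'=(I-A_j^2)w_j+A_jv_j .
\]
Equation \eqref{eq} then reads
\begin{equation}\label{eq2}
\tfrac ih(P_\theta-z)u=\sum_jJ_j(w_j'-w_j)+\cO(h^\infty).
\end{equation}
The wavefront set of the right hand side lies in the compact set
\[
\mathcal C_E=\bigcup_j\kappa_j\big(\supp a_j\times\supp\phi_-\times\{E\}\big).
\]
By ellipticity, over $B(0,R)$ the function $u$ is microlocalized on $p^{-1}(E)$.

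\emph{Incoming points.} By \eqref{eq2}, $(P_\theta-iq-z)u$ is, modulo $\cO(h^\infty)$, polynomially bounded and supported in a fixed compact subset of $B(0,R_0+1)$. Lemma \ref{l:out} and \eqref{convex} give
\begin{equation}\label{incoming}
u\equiv0\quad\text{near }p^{-1}(E)\cap\{|x|=R_0+2,\ H_p|x|^2<0\}.
\end{equation}

\emph{Crossing a box.} In $\Omega_j$, equation \eqref{eq2} becomes
\[
\partial_t\big(e^{-itz/h}U_j^*u\big)\equiv\phi_-(t)(w_j'-w_j).
\]
Both sides are microlocalized at energy $E$. So, after applying any transversal cutoff supported in $B_j$, this is an ordinary differential equation in $t$, valid modulo $\cO(h^\infty)$. The constant of integration is fixed by $S_ju=w_j$, because $\phi_+$ is supported before $\phi_-$. Thus, in the interior of $\Omega_j$,
\begin{equation}\label{box}
u\equiv\cK_jw_j\ \ \text{for }-2\epsilon\le t\le0,\qquad
u\equiv\cK_jw_j'\ \ \text{for }\epsilon\le t\le2\epsilon .
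\end{equation}

\emph{From one box to the next.} Let $\tau$ be the time from $\sigma_l$ to $\sigma_{l-1}$, and let $t\in\supp\phi_+$. The past trajectory of $\kappa_{j_{l-1}}(\sigma_{l-1},t,0)$, followed for time $\tau-2\epsilon$, ends at $\kappa_{j_l}(\sigma_l,t+2\epsilon,0)$. By the definition of the itinerary it misses $\mathcal C_0$. By compactness, nearby segments of energy $E$ miss $\mathcal C_E$ if $\delta$ is small. Then (P) and \eqref{box} give
\begin{equation}\label{rec}
w_{j_{l-1}}\equiv T_lw'_{j_l}=T_lA_{j_l}v_{j_l}+T_l(I-A_{j_l}^2)w_{j_l}
\quad\text{near }\sigma_{l-1}.
\end{equation}

\emph{The end of the itinerary.} If the past of $\sigma_m$ escapes without meeting $\supp a$, the same argument and \eqref{incoming} give $w_{j_m}\equiv0$ near $\sigma_m$. Otherwise $m\ge1$ and $a=1$ near $\sigma_m$, so that $(I-A_{j_m}^2)w_{j_m}\equiv0$ there. In both cases, iterating \eqref{rec} gives \eqref{Msigma}. The neighbourhoods and $\delta$ were chosen using only the classical flow.
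\end{proof}

Cover $\supp a$ by finitely many of the sets $\omega$, and take the smallest of the corresponding $\delta$. Decrease it if necessary so that Lemma \ref{l:past} applies for $|E|\le\delta$. Choose $\psi_\omega\in\CIc(\omega)$ with $\sum\psi_\omega=1$ near $\supp a$, and define
\begin{equation}\label{defM}
(\cM(z)v)_j=a_j^w\sum_{\omega\subset\Sigma_j}\psi_\omega^w\,\cM_{\sigma_0(\omega)}(z)v .
\end{equation}
By \S\ref{s:mono}, $\cM(z)$ is entire and $\|\cM(z)\|\le Ce^{C|\Im z|/h}$. For real $z$ it is a finite sum of Fourier integral operators. By Egorov's theorem, the part associated with a given segment is the unitary monodromy operator of that segment, composed with a pseudodifferential operator whose principal symbol is \eqref{weight}. This is the meaning of ``quantizing'' in Theorem \ref{t:1}. Proposition \ref{p:micro} says that
\begin{equation}\label{R+}
\eqref{eq}\quad\Longrightarrow\quad R_+(z)u=\cM(z)v+\cO(h^\infty).
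\end{equation}

\section{Well posedness and the effective Hamiltonian}\label{s:5}

\begin{prop}\label{p:inv}
For small $h$ and $z\in\cR(\delta,M_0,h)$, the operator $\cQ(z)$ is invertible, and $\|\cQ(z)^{-1}\|_{L^2\to H^2_h}\le h^{-C}$.
\end{prop}
\begin{proof}
Since $\cQ$ is Fredholm of index zero, it is enough to prove an a priori estimate. If the estimate fails, there is a sequence with $h\to0$, $\Re z\to E$, $\|u\|_{H_h^2}=1$ and $\cQ(z)u=\cO(h^\infty)$.

By \eqref{R+} with $v=0$ we have $R_+u=\cO(h^\infty)$. Hence $(P_\theta-z)u=\cO(h^\infty)$, and $S_ju\equiv0$ on $\bS^{\rm op}\cap\Sigma_j$. By \eqref{box}, $u\equiv0$ near $\kappa_j(\rho,0,E)$ for all $\rho\in\bS^{\rm op}\cap\Sigma_j$.

Lemma \ref{l:past}, \eqref{incoming} and (P) now show that $\WF(u)$ misses $p^{-1}(E)\cap\{|x|\le R_0+1\}$. By ellipticity $qu=\cO(h^\infty)$. Then \eqref{nt} gives $\|u\|_{H^2_h}=\cO(h^\infty)$, a contradiction.
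\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
Define
\[
M(z)=R_+(z)\cQ(z)^{-1}R_-(z).
\]
The effective Hamiltonian of \eqref{grushin} is then $M(z)-I$. The family $M$ is holomorphic, and $M=\Pi_hM\Pi_h$. Apply \eqref{R+} to $u=\cQ^{-1}R_-v$. It gives $(M-\cM)v=\cO(h^\infty)$ along every sequence of parameters $h,z$ and unit vectors $v$. Therefore $\|M-\cM\|=\cO(h^\infty)$ uniformly in $z$, which proves \eqref{main}.

Next,
\begin{equation}\label{factor}
\tfrac ih(P_\theta-z)=(I-R_-R_+\cQ^{-1})\,\cQ,\qquad
\det(I-R_-R_+\cQ^{-1})=\det(I-M).
\end{equation}
The family $\cQ$ is holomorphic and invertible. By Gohberg--Sigal theory \cite[\S C.4]{DZ}, the algebraic multiplicity of $z$ as an eigenvalue of $P_\theta$ is therefore its multiplicity as a zero of $\zeta$.

Finally, for $\Im z>0$ put $\mathcal G(z)=\frac hiR_+(P-z)^{-1}R_-$. The resolvent identity and Proposition \ref{p:nt} give $M=\mathcal G-\mathcal GM$. Since $\|\mathcal G\|\le Ch/\Im z$, we obtain
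\begin{equation}\label{upper}
M=(I+\mathcal G)^{-1}\mathcal G,\qquad\|M(z)\|\le Ch/\Im z,\qquad\text{for }\Im z\ge Ch .
\end{equation}
In particular $M$ does not depend on $\theta$ or $M_0$.
\end{proof}

The factorization \eqref{factor} also expresses the resolvent in terms of $M$:
\[
(P_\theta-z)^{-1}=\tfrac ih\big(\cQ^{-1}+\cQ^{-1}R_-(I-M)^{-1}R_+\cQ^{-1}\big).
\]

\section{Smaller matrices in discs of radius $\cO(h)$}\label{s:6}

In this section $z\in D(0,\beta h)$ with $\beta$ fixed, and constants may depend on $\beta$.

\subsection{Wave packets}
Choose a real $g\in\CIc((-\pi,\pi)^{n-1})$ with $\sum_{k\in\mathbb Z^{n-1}}g(y-k)^2=(2\pi)^{1-n}$. For $\nu=(j,\rho_\nu)$, with $\rho_\nu=(y_\nu,\eta_\nu)\in h^{1/2}\mathbb Z^{2n-2}$, let
\[
\varphi_\nu(y)=h^{(1-n)/4}g\big((y-y_\nu)/h^{1/2}\big)e^{iy\cdot\eta_\nu/h},
\]
placed in the $j$th component. By Parseval's formula, $\iota v=(\langle v,\varphi_\nu\rangle)_\nu$ is an isometry into $\ell^2$. So $\hM=\iota M\iota^*$ satisfies $\det(I-\hM)=\zeta$.

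Let $\cI$ be the finite set of $\nu$ with $\rho_\nu\in\supp\tilde a_j$, and let $\sigma_\nu\in\Sigma_j$ be the corresponding points. Because of the factors $a^w$ in \eqref{Msigma} and \eqref{defM}, deleting the rows and columns outside $\cI$ changes $\hM$ by $\cO(h^\infty)$ in norm.

Let $[\tau_1,\tau_2]\subset(0,\infty)$ contain the travel times of the holonomies occurring in $\cM$. For $\mu,\nu\in\cI$ put
\[
\Delta_{\mu\nu}=\min_{\tau_1\le\tau\le\tau_2}|\Phi^\tau\sigma_\nu-\sigma_\mu| .
\]
Then, for every $k$,
\begin{equation}\label{gabor}
|\hM_{\mu\nu}|\le C_k\big(1+h^{-1/2}\Delta_{\mu\nu}\big)^{-k}.
\end{equation}
This is the usual almost diagonalization of Fourier integral operators, see \cite{CNR}. To check it, let $T$ be a term of $\cM$, associated with a holonomy $F$. Let $f$ be an affine function with unit gradient such that $f(F\rho_\nu)=0$ and $f(\rho_\mu)=|\rho_\mu-F\rho_\nu|$. Egorov's theorem gives $\|(f^w)^kT\varphi_\nu\|=\cO(h^{k/2})$, and we also have $\|(f^w-f(\rho_\mu))^k\varphi_\mu\|=\cO(h^{k/2})$. The spectral theorem for $f^w$ then gives \eqref{gabor}.

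By transversality, for fixed $\nu$ at most $C(1+s)^{2n-2}$ indices $\mu$ satisfy $\Delta_{\mu\nu}\le sh^{1/2}$. The same is true with $\mu$ and $\nu$ exchanged. So Schur's test applies to \eqref{gabor}.

For a set $Z\subset\cI$ independent of $z$, let $\pi$ be the coordinate projection on $Z$. Put $\pi'=I-\pi$ and $\cN=\pi'\hM\pi'$. If $I-\cN$ is invertible, then $\zeta=\det(I-\cN)\det(I-M_Z)$, where
\begin{equation}\label{schur}
M_Z=\pi\hM\pi+\pi\hM\pi'(I-\cN)^{-1}\pi'\hM\pi .
\end{equation}
If $\|M(z)\|\le1/4$ then $\|M_Z(z)\|\le1/3$, and by \eqref{upper} this happens at $z=iCh$. Since $\beta$ is arbitrary, Lemma \ref{l:jensen} reduces Theorem \ref{t:2} to finding $Z$, of the stated cardinality, such that
\begin{equation}\label{goal}
\|(I-\cN)^{-1}\|\le h^{-C},\qquad\|M_Z\|\le C .
\end{equation}
These bounds are stable under $\cO(h^\infty)$ changes of $\hM$. We may therefore restrict $\hM$ to $\cI\times\cI$ when proving them.

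To count indices we use the following remark. Take the lattice cube centered at $\rho_\nu$ and flow it for times $|t|<\epsilon$. The resulting \emph{tubes} in $p^{-1}(0)$ are disjoint, and each has Liouville measure $2\epsilon h^{n-1}$.

\subsection{General trapping}
Choose $\Lambda'\in(\Lambda_{\max},\Lambda)$ and $\varrho\in(\Lambda'/2\Lambda,1/2)$, and put $T=\log(1/h)/(2\Lambda)$. Write $\nu\to\mu$ if $\Delta_{\mu\nu}\le h^\varrho$. By \eqref{gabor}, setting all the other entries equal to zero changes $\hM$ by $\cO(h^\infty)$, and we do so.

Let $m=\lceil(T+1)/\tau_1\rceil$. Let $Z$ be the set of midpoints $\nu_0$ of chains $\nu_{-m}\to\dots\to\nu_m$. No chain of $2m$ steps avoids $Z$, so $\cN^{2m}=0$. Since $m=\cO(\log(1/h))$, it follows that $\|(I-\cN)^{-1}\|\le h^{-C}$.

Every index on a chain from $Z$ to $Z$ has chains of $m$ steps both before and after it, and so belongs to $Z$. Hence the second term in \eqref{schur} vanishes. This proves \eqref{goal}, and shows that for the original matrix $M_Z=\pi\hM\pi+\cO(h^\infty)$.

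It remains to count $Z$. For $\nu\in Z$, a chain gives a curve $\gamma(t)$, $|t|\le T+1$, in $p^{-1}(0)\cap\{|x|\le R_0\}$, with $\gamma(0)=\sigma_\nu$. It consists of trajectory segments of duration at least $\tau_1$, separated by jumps of size at most $h^\varrho$.

Fix $t_1$ such that $\|d\Phi^{t_1}\|\le e^{\Lambda't_1}$ near $\mathcal T(t_1)$. The inverse matrices obey the same bound, since they are symplectic. Let $\rho$ be a point of the tube of $\nu$. It lies within $Ch^{1/2}$ of $\gamma(s)$ for some $|s|<\epsilon$. The distances $d_l=|\Phi^{lt_1}\rho-\gamma(s+lt_1)|$ satisfy
\[
d_{l+1}\le e^{\Lambda't_1}d_l+Ch^\varrho
\]
as long as they are small, and similarly for negative times. So the trajectory of $\rho$ stays within $Ch^\varrho e^{\Lambda'T}=o(1)$ of $\gamma$ for $|t|\le T$. Thus $\Phi^{-T}\rho\in\mathcal T(2T)$, and $2\epsilon h^{n-1}\#Z\le\mathcal V(2T)$. This proves (a).

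\subsection{Hyperbolic trapping}
Now suppose that on $K_0$ there is an invariant splitting $Tp^{-1}(0)=\RR H_p\oplus E^+\oplus E^-$, with $\|d\Phi^{\mp t}|_{E^\pm}\|\le Ce^{-\lambda_0t}$ for $t\ge0$. Put $D(\rho)=d(\rho,K_0)$.

\begin{lem}\label{l:hyp}
There are $C,\lambda>0$ with the following property. If $\rho\in p^{-1}(0)$, $t_\pm\ge0$, and both points $\Phi^{\pm t_\pm}\rho$ lie in $\{|x|\le R_0\}$, then
\[
D(\rho)\le Ce^{-\lambda\min(t_+,t_-)}\max_\pm D(\Phi^{\pm t_\pm}\rho).
\]
\end{lem}
\begin{proof}
Fix a large $t_1$, and let $D_*=\max_\pm D(\Phi^{\pm t_1}\rho)$. Choose $\sigma_\pm\in K_0$ with $|\Phi^{\pm t_1}\rho-\Phi^{\pm t_1}\sigma_\pm|\le D_*$. As $\rho$ approaches $K_0$ we have $|\rho-\sigma_\pm|=\cO_{t_1}(D_*)$. By linearization, the $E^\pm$ component of $\rho-\sigma_\pm$ is at most $Ce^{-\lambda_0t_1}D_*+o(D_*)$, with $C$ independent of $t_1$.

Let $\sigma$ be the intersection of the local stable manifold of $\sigma_+$ with the local weak unstable manifold of $\sigma_-$; see \cite[\S17.4]{KH}. Its trajectory is bounded, so $\sigma\in K_0$. The $E^\pm$ component of $\sigma-\sigma_\pm$ is $o(D_*)$. Moving $\sigma$ along its trajectory removes the flow component of $\rho-\sigma$. We conclude that $D(\rho)\le D_*/2$ for $\rho$ in a neighbourhood $\mathcal W$ of $K_0$.

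Consequently, as long as the trajectory stays in $\mathcal W$, the numbers $D(\Phi^{lt_1}\rho)$ at least double at each step in one of the two time directions. By compactness, a segment in $\{|x|\le R_0\}$ lies in $\mathcal W$ except for a bounded time at each end. In bounded time $D$ changes by a bounded factor, and the lemma follows.
\end{proof}

Let $\ell=Ah^{1/2}$, with $A\ge1$ to be chosen, and put $Z=\{\nu\in\cI:D(\sigma_\nu)\le\ell\}$. The tubes of these indices lie in $\{D\le C\ell\}$. A covering argument gives $\vol\{D\le C\ell\}\le C_A\vol\{D\le h^{1/2}\}$. So $\#Z$ satisfies the bound in (b).

\begin{lem}\label{l:cost}
Let $\nu_0,\dots,\nu_m\in\cI$, with $\nu_1,\dots,\nu_{m-1}\notin Z$. Put
\[
y_i=\log(1+D(\sigma_{\nu_i})/\ell),\qquad c_i=\log(1+\Delta_{\nu_i\nu_{i-1}}/\ell).
\]
Then $m\le C_0\big(1+y_0+y_m+\sum_ic_i\big)$, with $C_0$ independent of $\ell$.
\end{lem}
\begin{proof}
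Fix $m_0$ such that $Ce^{-\lambda m_0\tau_1}\le1/4$ in Lemma \ref{l:hyp}. For $0\le l\le l_*=\lfloor m/m_0\rfloor$ put $D_l=D(\sigma_{\nu_{lm_0}})$ and $Y_l=y_{lm_0}$. For $0<l<l_*$ let $\Delta_l$ be the largest jump $\Delta_{\nu_i\nu_{i-1}}$ with $(l-1)m_0<i\le(l+1)m_0$. The trajectory of $\sigma_{\nu_{lm_0}}$ passes within $C\Delta_l$ of $\sigma_{\nu_{(l\pm1)m_0}}$, at times $\pm t_\pm$ with $t_\pm\ge m_0\tau_1$.

Call $l$ \emph{good} if $0<l<l_*$ and $\Delta_l\le c_*D_l$, and \emph{bad} otherwise. If the constant $c_*$ is small, Lemma \ref{l:hyp} gives $\max(D_{l-1},D_{l+1})\ge2D_l$ for every good $l$.

Starting from a good index, where $D_l>\ell$, the sequence therefore keeps doubling in one direction until it reaches a bad index. Let $l'<l''$ be consecutive bad indices. Starting midway between them, we obtain
\[
l''-l'\le C(1+Y_{l'}+Y_{l''}).
\]
For a bad index with $0<l<l_*$ we have $\log2\le Y_l\le C\log(1+\Delta_l/\ell)$. Also $Y_{l_*}\le C(1+y_m+\sum c_i)$, since $D(\sigma_{\nu_{i-1}})\le C(D(\sigma_{\nu_i})+\Delta_{\nu_i\nu_{i-1}})$. Now sum over consecutive bad indices, noting that each jump enters at most two of the $\Delta_l$.
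\end{proof}

Put $H_{\mu\nu}=|\hM_{\mu\nu}|(1+\Delta_{\mu\nu}/\ell)^k$. The last factor is at most $e$ when $\Delta_{\mu\nu}\le\ell/k$. By \eqref{gabor}, the remaining entries contribute at most $1$ to each row sum and each column sum, provided $A\ge A(k)$. Hence $\|H\|\le C_*$, with $C_*$ independent of $k$. Fix $k$ with $C_*e^{-k/C_0}\le1/2$, and then fix $A$.

By Lemma \ref{l:cost}, along any path whose interior indices avoid $Z$,
\[
\prod_{i=1}^m|\hM_{\nu_i\nu_{i-1}}|\le e^{k(1+y_0+y_m)}\,e^{-km/C_0}\prod_{i=1}^mH_{\nu_i\nu_{i-1}} .
\]
We always have $e^{y_i}\le Ch^{-1/2}$, and on $Z$ we have $e^{y_i}\le2$. Summing over paths gives
\[
\|\cN^m\|\le2^{-m}h^{-C},\qquad\|\pi\hM\pi'\cN^m\pi'\hM\pi\|\le C2^{-m}.
\]
This proves \eqref{goal} and completes the proof of Theorem \ref{t:2}.

\section{Lower bounds in larger discs}\label{s:7}

Let $P$ be given by \eqref{schr}, with $V$ admissible. For an integer $s>n/2$, let $\|\cdot\|_s$ be the norm of the ordinary Sobolev space $H^s_0(\BB)$. Theorem \ref{t:3} will follow from the next proposition.

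\begin{prop}\label{p:many}
For any $s>n/2$, $L>0$ and $\eta\in(0,1/2)$ there is $\beta>0$ with the following property. For every small $h$ there is a real $W\in\CIc(\BB)$ such that
\[
\|W\|_s\le h^L,\qquad N_{V+W}(\beta,h)>h^{1-n+\eta}.
\]
\end{prop}

\subsection{Perturbed quantum maps}
Since $V$ is flat on $\partial\BB$, \eqref{convex} holds with a radius $R_0'$ smaller than that of $\BB$. Since $K_0$ is not open, there are nontrapped points of $p^{-1}(0)$ converging to $K_0$. By time reversal we may assume that they escape in the future. Their exit points from $\{|x|\le R_0'\}$ accumulate at a point whose trajectory is bounded in the past and unbounded in the future. Let $\sigma_*$ be a later point of this trajectory, with $|x|>R_0'$ and $x\in\BB$.

Take a weighted section inside $\{|x|<R_0'\}$. Add to it a disc $\Sigma_0$ through $\sigma_*$, with $a_0=1$ near $\sigma_*$. Choose $\Sigma_0$ so small that trajectories leaving it never meet $\bS$ again. We may assume that the boxes and the ranges of the $U_j$ lie over a ball $\BB'\Subset\BB$, and we take for $R_0$ the radius of $\BB$.

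We apply \S\ref{s:5} with $M_0=1$, and we take $z\in D(0,\beta h)$ with $\beta$ fixed. In this section \emph{the exponents in $h^{\pm C}$ depend only on $V$ and $s$}. Other constants, and the smallness of $h$, may depend on all the fixed parameters.

By Proposition \ref{p:inv} there is $L_0$ such that the following holds for all complex $W$ with $\|W\|_s\le h^{L_0}$. The operator $\cQ_W=\cQ+\frac ihW$ has an inverse of norm at most $h^{-C}$, and $M_W=R_+\cQ_W^{-1}R_-$ satisfies $\|M_W-M\|\le h^n$. Put
\[
X_W=I-M_W,\qquad\zeta_W=\det X_W,\qquad X=I-M .
\]
These depend holomorphically on $z$ and $W$, and by \eqref{main},
\begin{equation}\label{zup}
\|X_W\|\le C,\qquad\log|\zeta_W|\le Ch^{1-n}.
\end{equation}
For real smooth $W$, the factorization \eqref{factor} shows that the zeros of $\zeta_W$ are the resonances of $P+W$.

\subsection{Small singular values}
\begin{lem}\label{l:small}
For $\varrho\in(0,1/4)$ there is $c>0$ such that the following holds for any fixed $\beta\ge\beta_1>0$ and small $h$. If $z\in D(0,\beta h)$ and $\Im z\le-\beta_1h$, then $X(z)$ has at least $ch^{(1-2\varrho)(1-n)}$ singular values not exceeding $h^{c\beta_1-C}$.
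\end{lem}
\begin{proof}
Let $\mathcal E\subset L^2(\RR^{n-1})$ be spanned by the eigenfunctions, with eigenvalue at most $h^{2\varrho}$, of the harmonic oscillator centered at $\sigma_*\in B_0$. Its dimension is at least $ch^{(1-2\varrho)(1-n)}$. For a unit vector $v\in\mathcal E$ and $T=c\log(1/h)$, put
\[
u=\int_{-T}^0e^{-it(P-z)/h}J_0v\,dt .
\]
Then
\[
\tfrac ih(P-z)u=-J_0v+g,\qquad g=e^{iT(P-z)/h}J_0v=\cO(h^{c\beta_1}).
\]

The state $J_0v$ is microlocalized within $Ch^\varrho$ of the segment $\kappa_0(\{\sigma_*\}\times\supp\phi_-\times\{0\})$. Take $c$ small, depending only on $\varrho$ and $V$. By Egorov's theorem for logarithmic times \cite[\S11.4]{Zw}, the integrand is then microlocalized within $h^{\varrho/2}$ of the image of this segment under $\Phi^t$, uniformly for $-T\le t\le0$. These images stay over $\BB$. So we may replace $P$ by $P_\theta$ in the equation for $u$, with an error $\cO(h^\infty)$.

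Let $e=R_+u$. The past of $\sigma_*$ does not return to $\Sigma_0$, so the times $t\le-2\epsilon$ contribute $\cO(h^\infty)$ to the component $e_0=A_0S_0u$. For $-2\epsilon\le t\le0$ the integrand is $\phi_-(t'-t)e^{it'z/h}v$ in the normal form, where $t'$ is the flow coordinate. For $t'\in\supp\phi_+$, its integral in $t$ is $e^{it'z/h}v$. Hence $e_0=v+\cO(h^\infty)$.

Put $\tilde v=(v,0,\dots,0)$. Then $\cQ u=R_-(e-\tilde v)+g+\cO(h^\infty)$, and so
\[
e=M(e-\tilde v)+R_+\cQ^{-1}g+\cO(h^\infty).
\]
No trajectory goes from $\Sigma_0$ to $\bS$, so $\cM\tilde v=0$. Therefore $\|Xe\|\le h^{c\beta_1-C}\|e\|$. The map $v\mapsto e$ is linear and injective, and the min-max principle gives the lemma.
\end{proof}

\subsection{Lifting the singular values}
\begin{lem}\label{l:lift}
There is $C_2$, depending only on $V$ and $s$, with the following property. Let $L\ge L_0$, $\mu=h^{L+C_2}$ and $z\in D(0,\beta h)$. For small $h$ there is a complex $W$ with $\|W\|_s\le h^L$ such that
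\[
|\zeta_W(z)|^2\ge\tfrac12\det\big(X(z)^*X(z)+\mu^2\big).
\]
\end{lem}
\begin{proof}
On the ball $\|W\|_s\le h^L$ consider
\[
\Psi(W)=\log\det(X_W^*X_W+\mu^2)-h^{-2L-n}\|W\|_s^2 .
\]
The embedding $H^s_0(\BB)\subset C^0$ is compact, so $\Psi$ is weakly upper semicontinuous and attains its maximum at some $W$. The first term is $\cO(h^{1-n}\log(1/h))$, while the penalty equals $h^{-n}$ on the boundary. So $W$ is an interior point.

We claim that every singular value of $X_W$ exceeds $t=h^{-n}\mu$. The claim proves the lemma, because it gives
\[
2|\zeta_W|^2\ge\det(X_W^*X_W+\mu^2)\ge e^{\Psi(W)}\ge e^{\Psi(0)}.
\]

For $\|W'\|_s\le1$ let
\[
Y=\partial_\lambda X_{W+\lambda W'}|_{\lambda=0}=\tfrac ihR_+\cQ_W^{-1}W'\cQ_W^{-1}R_- .
\]
For a holomorphic matrix $X(\lambda)$ with derivative $Y$, direct differentiation gives
\[
\partial_\lambda\partial_{\bar\lambda}\log\det(X^*X+\mu^2)
=\mu^2\big\|(XX^*+\mu^2)^{-1/2}\,Y\,(X^*X+\mu^2)^{-1/2}\big\|_{\rm HS}^2 .
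\]
At the maximum of $\Psi$ this is at most $h^{-2L-n}$. Hence, for all vectors $e$ and $f$,
\begin{equation}\label{levi}
|\langle Ye,f\rangle|\le\mu^{-1}h^{-L-n/2}\big(\|X_We\|+\mu\|e\|\big)\big(\|X_W^*f\|+\mu\|f\|\big).
\end{equation}

Suppose that $\|e\|=1$ and $\|X_We\|\le t$, and put $u=\cQ_W^{-1}R_-e$. Then
\[
\tfrac ih(P_\theta+W-z)u=R_-X_We,\qquad R_+u=e-X_We .
\]
In particular $\|u\|_{H^2_h}\le h^{-C}$ and $\|u\|_{L^2(\BB')}\ge h^C$.

The operator $P_\theta+W$ is symmetric for the bilinear pairing $(u,g)=\int ug\,dx$ on the scaled contour. Define $f$ by $\langle e',f\rangle=(u,R_-e')$ for all $e'$, so that $\|f\|\le h^{-C}$. Writing $g=\cQ_W\cQ_W^{-1}g$ and using the symmetry, we find for every $g\in L^2$
\[
(u,g)=\big(R_-X_We,\cQ_W^{-1}g\big)+\langle R_+\cQ_W^{-1}g,f\rangle .
\]
The first term on the right is at most $h^{-C}t\|g\|$. Taking $g=R_-e'$ gives $\|X_W^*f\|\le h^{-C}t$. Taking $g=W'u$ gives
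\[
\langle Ye,f\rangle=\tfrac ih\int W'u^2\,dx+\cO(h^{-C}t).
\]
Inserting this in \eqref{levi}, we obtain
\begin{equation}\label{tiny}
\Big|\int W'u^2\,dx\Big|\le h^{C_2-C}\qquad\text{whenever }\|W'\|_s\le1 ,
\end{equation}
with $C$ independent of $C_2$.

On the other hand, let $W''$ be the mollification at scale $\varsigma$ of $\mathbf 1_{\BB'}\bar u^2/|u|^2$, taken to be $0$ where $u=0$. Then $\|W''\|_s\le C\varsigma^{-s}$ and
\[
\int W''u^2\,dx=\|u\|^2_{L^2(\BB')}+\cO\big(\varsigma\|\nabla(u^2)\|_{L^1(\BB)}\big).
\]
We have $\|\nabla(u^2)\|_{L^1(\BB)}\le h^{-C}$. Take for $\varsigma$ a suitable fixed power of $h$, and normalize $W''$. The result is a $W'$ for which the integral in \eqref{tiny} is at least $h^C$. For large $C_2$ this is a contradiction, and the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{p:many}}
We may assume that $L\ge L_0$. Put $\varrho=\eta/(8(n-1))$ and $\mu=h^{L+1+C_2}$. Choose $\beta_1$ so large that $c\beta_1-C\ge L+1+C_2$ in Lemma \ref{l:small}, and let $\mathbb D=D(-2i\beta_1h,\beta_1h)$.

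Let $z_1\in\mathbb D$ with $\zeta(z_1)\ne0$. By Lemma \ref{l:small}, $X(z_1)$ has at least $ch^{1-n+\eta/4}$ singular values not exceeding $\mu$. Lemma \ref{l:lift}, applied with $L+1$, then gives a complex $W$ with
\begin{equation}\label{low}
\|W\|_s\le h^{L+1},\qquad\log|\zeta_W(z_1)/\zeta(z_1)|\ge c'h^{1-n+\eta/4}.
\end{equation}
We show that this is impossible if real perturbations have few resonances.

By \eqref{upper} there is $z_0=iC_1h$ such that $\|M(z)\|\le1/4$ for $|z-z_0|\le h$. Write $z=z_0+hw$. For $|w|\le1$ and $\|W\|_s\le h^L$, the function $\zeta_W$ does not vanish, and
\begin{equation}\label{top}
\log|\zeta_W|\ge-Ch^{1-n},\qquad\log|\zeta_W/\zeta|=\cO(1).
\end{equation}
Choose $b\ge2$ with $\mathbb D\subset\{|w|\le b\}$. Then choose $\beta$ with $\{|w|\le4b^2\}\subset D(0,\beta h)$.

Suppose that, for a sequence $h\to0$, we have $N_{V+W}(\beta,h)\le r:=h^{1-n+\eta}$ for all real $W\in\CIc(\BB)$ with $\|W\|_s\le h^L$. For such $W$ write $\zeta_W=\pi_We^{g_W}$ in $\{|w|<4b^2\}$. Here $\pi_W$ is the Blaschke product of the zeros in that disc, and it has at most $r$ factors.

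By \eqref{zup} and the maximum principle, $\Re g_W\le Ch^{1-n}$. By \eqref{top} and Harnack's inequality, $|\Re g_W|\le Ch^{1-n}$ for $|w|\le3b^2$. There are no zeros in $\{|w|\le1\}$, so $\log|\pi_W|=\cO(r)$ for $|w|\le1/2$. All of this applies in particular to $W=0$. Therefore
\[
\Re(g_W-g_0)=\cO(r)\ \text{ for }|w|\le\tfrac12,\qquad
\Re(g_W-g_0)=\cO(h^{1-n})\ \text{ for }|w|\le3b^2 .
\]
Apply the Borel--Carath\'eodory inequality, and then the three circles theorem with radii $1/4$, $b$ and $2b^2$. Since $\log(2b)/\log(8b^2)\ge1/3$, we get
\[
|\Re(g_W-g_0)|\le Ch^{1-n+\eta/3}\quad\text{for }|w|\le b .
\]
The mean value of $\log|\pi_0|$ over $\mathbb D$ is at least $-Cr$. So there is $z_1\in\mathbb D$, independent of $W$, with $\log|\pi_0(z_1)|\ge-Cr$. Since $|\pi_W|\le1$, we obtain
\begin{equation}\label{real}
\log|\zeta(z_1)|\ge-Ch^{1-n},\qquad\log|\zeta_W(z_1)/\zeta(z_1)|\le Ch^{1-n+\eta/3}.
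\end{equation}
By density, \eqref{real} holds for all real $W\in H^s_0(\BB)$ with $\|W\|_s\le h^L$.

Now let $W=W_1+iW_2$ be the potential in \eqref{low}, with $W_1$ and $W_2$ real. The function
\[
\lambda\longmapsto\log|\zeta_{W_1+\lambda W_2}(z_1)/\zeta(z_1)|
\]
is subharmonic for $|\lambda|\le1/(2h)$. By \eqref{zup} and \eqref{real} it is at most $Ch^{1-n}$ there, and at most $Ch^{1-n+\eta/3}$ for real $\lambda$. In the upper half disc, the semicircle has harmonic measure $\cO(h)$ as seen from $\lambda=i$. So the value at $i$ is at most
\[
Ch^{1-n+\eta/3}+Ch^{2-n}.
\]
For small $h$ this contradicts \eqref{low}. \qed

\subsection{Proof of Theorem \ref{t:3}}
For large integers $k$, apply Proposition \ref{p:many} with $s=L=k$ and $\eta=1/k$. It gives a radius $\beta_k$ and a threshold $h_k$. Let $k(h)\to\infty$ so slowly that $h<h_{k(h)}$ and $\beta_{k(h)}\le\beta(h)$. The corresponding potentials $W_h$ prove (i).

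For (ii), let $\mathcal U_k$ be the set of $V\in\mathcal U$ such that $N_V(\beta(h),h)>h^{1-n+1/k}$ for some $h<1/k$. For fixed $h$, the resonances in an open disc persist, with their total multiplicity, under small changes of $V$. So $\mathcal U_k$ is open. By (i) it is dense in $\mathcal U$. On the residual set $\bigcap_k\mathcal U_k$ the upper limit is therefore at least $n-1$. It is at most $n-1$, because \eqref{main}, \eqref{upper} and Lemma \ref{l:jensen} give $N_V(\beta(h),h)\le C\beta(h)h^{1-n}$. \qed

\end{document}
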